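# An FPRAS for #BIS on planar graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a fully polynomial randomised approximation scheme (FPRAS) for counting independent sets in planar bipartite graphs. More generally, we give an FPRAS and a polynomial-time sampler for every ferromagnetic two-spin system on graphs of bounded genus. There is no restriction on degrees, temperatures, boundary conditions, or the signs and sizes of the external fields. This covers the hard-core model on every subgraph of $\mathbb Z^2$ at every fugacity, and every realisation of the two-dimensional random-field Ising model at every temperature.

## 1. Introduction

The main obstacle to sampling ferromagnets at low temperature is #BIS, the problem of approximately counting independent sets in a bipartite graph [5]. It is equivalent to approximating the ferromagnetic Ising partition function with fields of mixed signs [7], and it reduces to the ferromagnetic Potts model [8]. It is neither known to have an FPRAS nor known to be NP-hard.

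A large body of work asks which geometric assumptions remove this obstacle. For example, Huijben, Patel and Regts [13] sample the Potts model at sufficiently low temperature when the cycle space has a generating set with bounded overlaps. They also show that their chain mixes slowly at other temperatures, even on the planar grid.

We show that for #BIS itself, planarity alone suffices, at all values of the parameters.

### 1.1 The result

A *two-spin system* on a simple graph $G=(V,E)$ consists of vertex weights $\lambda_v:\{0,1\}\to\mathbb Q_{\ge0}$ and edge weights $\psi_{uv}:\{0,1\}^2\to\mathbb Q_{\ge 0}$, with the convention $\psi_{vu}(b,a)=\psi_{uv}(a,b)$. For $x\in\{0,1\}^V$ put

$$
w(x)=\prod_{v\in V}\lambda_v(x_v)\prod_{uv\in E}\psi_{uv}(x_u,x_v),\qquad Z=\sum_x w(x).
$$

If $Z>0$, the Gibbs distribution is $\mu=w/Z$. The system is *ferromagnetic* if every edge satisfies

$$
\psi_e(0,0)\,\psi_e(1,1)\ \ge\ \psi_e(0,1)\,\psi_e(1,0). \tag{1}
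$$

All weights are part of the input and are written in binary. Let $N$ be the input length. Recall that planar graphs have Euler genus $0$ and toroidal graphs have Euler genus at most $2$.

**Theorem 1.** Fix $g\ge0$. There are randomised algorithms with the following guarantees, for every ferromagnetic two-spin system on a graph of Euler genus at most $g$ and all $\varepsilon,\delta\in(0,1/2)$.

(a) In time $\mathrm{poly}(N,1/\varepsilon,\log(1/\delta))$, the first outputs a number that lies in $[(1-\varepsilon)Z,(1+\varepsilon)Z]$ with probability at least $1-\delta$.

(b) If $Z>0$, then in time $\mathrm{poly}(N,\log(1/\delta))$ the second outputs a configuration whose law is within total variation distance $\delta$ of $\mu$.

**Corollary 2.** On planar graphs, and on graphs of any fixed genus, each of the following has an FPRAS and a polynomial-time approximate sampler.

1. The hard-core model on bipartite graphs, with arbitrary vertex fugacities. In particular, planar #BIS has an FPRAS.
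2. Every antiferromagnetic two-spin system on a bipartite graph.
3. The ferromagnetic Ising model with arbitrary couplings and arbitrary local fields.
4. Downsets of a partial order, where the graph is its cover graph.

*Proof.* Antiferromagnetic means that (1) is reversed. Exchanging the names $0$ and $1$ on one side of the bipartition restores (1). This gives item 2 and its special case, item 1. Item 3 is immediate. For item 4, use $\psi_{uv}(a,b)=\mathbf 1[a\le b]$ whenever $u$ covers $v$. ∎

### 1.2 Previous results

**General graphs.** Jerrum and Sinclair [14] gave an FPRAS for the ferromagnetic Ising model when all fields favour the same spin. Weitz [21] handled the hard-core model on bounded-degree graphs below the tree uniqueness threshold. For unrestricted #BIS, Liu and Yin [17] recently obtained running time $\exp(O(n^{1/3}\log^{4/3}n))$. We know of no better published bound for planar #BIS.

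**Planar graphs.** Exactly counting independent sets in planar bipartite graphs is #P-hard [20]. Guo and Zhang [10] gave an FPRAS for the planar hard-core model at fugacity $\lambda<1/1443$. For $\lambda\ge1$, Goldberg, Jerrum and McQuillan [9] gave an approximation scheme for $\log Z$, which determines $Z$ only up to an exponential factor.

They also proved that general planar graphs admit no FPRAS at $\lambda\ge312$ unless NP = RP. So bipartiteness cannot be dropped from item 1 of Corollary 2.

**Lattices and random fields.** Helmuth, Perkins and Regts [12] treat the hard-core model at sufficiently large fugacity, on tori and on lattice regions with suitable boundary conditions. Known algorithms for the random-field Ising model apply to typical realisations, under a strong-disorder [11] or correlation-decay [6] assumption.

Theorem 1 needs none of these restrictions on the parameters. It applies at critical points and at phase coexistence.

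### 1.3 The method

We add the vertices one at a time. In the planar case, the edges leaving the current vertex set all point into one face, so they have a cyclic order. A boundary condition is a binary string indexed by these edges. Call it *simple* if it changes value only a bounded number of times. There are polynomially many simple boundary conditions. The algorithm alternates between two steps.

1. **Samples for simple boundary conditions give approximate counts for all boundary conditions.** Cut the boundary into four arcs. A configuration cannot contain both a path of 1s between the first and third arcs and a path of 0s between the second and fourth. In either case it can be produced by merging two samples whose boundary conditions have a constant fraction fewer changes. The recursion has logarithmic depth and loses a constant factor per level.

2. **Approximate counts for all boundary conditions give exact samples with one more vertex.** This step removes the error, so errors do not accumulate as vertices are added.

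Several ingredients are borrowed. The merge uses the two-replica cluster representation of Redner, Machta and Chayes [19], a relative of van den Berg's disagreement percolation [3]. Step 2 is the rejection method of Jerrum, Valiant and Vazirani [16]. Alternating between stored samples and counting oracles follows the #NFA algorithm of Arenas, Croquevielle, Jayaram and Riveros [2]. Our bound on partition functions is analogous to the inequalities between hole patterns of Jerrum, Sinclair and Vigoda [15].

The new ingredient is the logarithmic-depth reduction in Step 1.

## 2. Preliminaries

Write $n=|V|$ and $m=|E|$. Throughout, $g$ is fixed and polynomial bounds may depend on it. A positive number $\widehat Y$ is *$\beta$-accurate* for $Y>0$ if $|\ln(\widehat Y/Y)|\le\beta$. Random choices with rational probabilities are made exactly from fair bits, by rejection.

### 2.1 Reduction to connected graphs and positive weights

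Components can be treated separately, so assume that $G$ is connected and $m\ge2$.

Whether $Z>0$ is an instance of 2-SAT, so assume $Z>0$. Rescale each weight function to have integer values, all at most $M$. Then $Z\ge1$. Given $\zeta\in(0,1)$, put $\eta=\zeta\,2^{-n}M^{-(n+m)}$ and make the following replacements:

- each zero value of $\lambda_v$, $\psi_e(0,0)$ or $\psi_e(1,1)$ becomes $\eta$;
- each zero value of $\psi_e(0,1)$ or $\psi_e(1,0)$ becomes $\eta^2/M$.

Condition (1) is preserved. If $\psi_e(0,1)\psi_e(1,0)$ was positive, then all four values were positive and nothing changes. Otherwise the right side of (1) is now at most $\eta^2$ and the left side is at least $\eta^2$.

Configurations of positive weight keep their weight. The others acquire total weight at most $\zeta\le\zeta Z$. So $Z$ changes by a factor of at most $1+\zeta$, and $\mu$ changes by at most $\zeta$ in total variation. The new input has length $\mathrm{poly}(N,\log(1/\zeta))$.

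We take $\zeta$ to be a small multiple of $\varepsilon$ for counting, or of $\delta$ for sampling. From now on, **all weights are positive**.

### 2.2 Levels and boundary conditions

Compute an embedding of $G$ in a closed surface $\Sigma$ of Euler genus at most $g$. This takes polynomial time for fixed $g$ [18].

List the vertices as $v_1,\dots,v_n$ in reverse breadth-first order. Then $\{v_{j+1},\dots,v_n\}$ induces a connected graph for every $j<n$. Let $D_j=\{v_1,\dots,v_j\}$, and let $B_j$ be the set of edges with exactly one end in $D_j$. We call that end the *inner end*. Note that $B_0=B_n=\emptyset$.

For $0<j<n$, contract a spanning tree of $G-D_j$ to a single vertex $r$ and delete the resulting loops. This gives a multigraph $G_j$ on $D_j\cup\{r\}$, embedded in $\Sigma$, in which the edges at $r$ are exactly $B_j$. Order $B_j$ linearly by going once around $r$.

A *boundary condition at level $j$* is any string $\tau\in\{0,1\}^{B_j}$. Two edges with the same outer end may receive different values. For $x\in\{0,1\}^{D_j}$ define

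$$
w_j^\tau(x)=\prod_{v\in D_j}\lambda_v(x_v)\prod_{uv\in E(G[D_j])}\psi_{uv}(x_u,x_v)\prod_{\substack{e=uv\in B_j\\ u\in D_j}}\psi_{uv}(x_u,\tau_e).
$$

Let $Z_j(\tau)=\sum_xw_j^\tau(x)$ and $\mu_j^\tau=w_j^\tau/Z_j(\tau)$. At levels $0$ and $n$ the only boundary condition is the empty string, and $Z_0=1$, $Z_n=Z$.

Fixing the spin of $v_j$ leads from level $j$ to level $j-1$. Given $\tau$ at level $j\ge1$ and $a\in\{0,1\}$, define $\tau[a]$ at level $j-1$ as follows. Edges of $B_{j-1}$ incident with $v_j$ get the value $a$. Every other edge of $B_{j-1}$ lies in $B_j$ and keeps its value. Put

$$
f_j(\tau,a)=\lambda_{v_j}(a)\prod_{e=v_ju\in B_j}\psi_{v_ju}(a,\tau_e).
$$

Then, for $x'\in\{0,1\}^{D_{j-1}}$,

$$
w_j^\tau(x',a)=f_j(\tau,a)\,w_{j-1}^{\tau[a]}(x'),\qquad
Z_j(\tau)=\sum_{a\in\{0,1\}}f_j(\tau,a)\,Z_{j-1}(\tau[a]). \tag{2}
$$

## 3. Crossing and merging

In this section and the next, fix a level $0<j<n$. We write $D$, $B$, $w^\tau$, $Z(\tau)$ and $\mu^\tau$ without the subscript.

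A *split* is a triple $o=(I,J,c)$, where $I,J\subseteq B$ are disjoint and $c\in\{0,1\}$. A configuration $x\in\{0,1\}^D$ *links* $o$ if $G[D]$ contains a path, all of whose vertices have spin $c$, from the inner end of an edge of $I$ to the inner end of an edge of $J$. The path may be a single vertex.

Let $A_o$ be the set of configurations that do **not** link $o$.

### 3.1 A bounded number of splits covers every configuration

Put $t=2g+2$. The next lemma is the only place where the embedding is used.

**Lemma 3 (crossing).** Partition $B$ into consecutive intervals $J_1,\dots,J_{2t}$. Consider the $t$ splits

$$
(J_{4i+1},J_{4i+3},1),\qquad (J_{4i+2},J_{4i+4},0),\qquad i=0,\dots,g. \tag{3}
$$

Every $x\in\{0,1\}^D$ belongs to $A_o$ for at least one of these splits $o$.

*Proof.* Suppose that $x$ links all of them. Close each linking path through $r$, using its two edges of $B$. This gives cycles $C_0,\dots,C_g$ in $G_j$ from the splits with $c=1$, and cycles $C'_0,\dots,C'_g$ from those with $c=0$.

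Apart from $r$, the vertices of $C_i$ have spin $1$ and those of $C'_k$ have spin $0$. So these two simple closed curves meet only at $r$.

If $i=k$, their edges alternate around $r$, so the curves cross there. If $i\ne k$, their edges lie in disjoint arcs around $r$, so the curves only touch. Hence the mod 2 intersection number of $C_i$ and $C'_k$ is $1$ exactly when $i=k$.

The mod 2 intersection number is a bilinear form on $H_1(\Sigma;\mathbb Z_2)$. It follows that $C_0,\dots,C_g$ are linearly independent in this space. But its dimension is the Euler genus of $\Sigma$, which is at most $g$, a contradiction. ∎

For planar graphs, the proof just says that two closed curves on the sphere cannot cross exactly once.

### 3.2 Merging two samples

Fix a split $o=(I,J,c)$ and a boundary condition $\tau$. For $S\subseteq B$, let $\tau^S$ be obtained from $\tau$ by overwriting all entries in $S$ with $1-c$. Define

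$$
P_o(\tau)=\frac{Z(\tau^I)\,Z(\tau^J)}{Z(\tau^{I\cup J})}.
$$

**Lemma 4 (merging).**

(a) $P_o(\tau)\le Z(\tau)$.

(b) There is a randomised procedure $\mathrm{Merge}_{o,\tau}$, running in expected polynomial time, that maps two configurations on $D$ to one. If $y\sim\mu^{\tau^J}$ and $z\sim\mu^{\tau^I}$ are independent, then

$$
\Pr[\mathrm{Merge}_{o,\tau}(y,z)=x]=\frac{w^\tau(x)}{P_o(\tau)}\qquad\text{for every }x\in A_o. \tag{4}
$$

Part (a) is also a consequence of the four functions theorem [1]. The following proof gives both parts.

*Proof.* Exchanging the names $0$ and $1$ everywhere preserves (1), so assume $c=1$.

Form a graph $H$ from $G[D]$ by adding each edge of $B$ with its own new outer end. These new vertices have degree one. We call them *terminals* and identify them with the elements of $B$. A configuration on $D$ together with a boundary condition is then a configuration on $H$.

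*The two-replica representation.* Let $y,z$ be configurations on $H$. Call an edge $e=uv$ *aligned* if $y_u=y_v\ne z_u=z_v$. Put

$$
\Delta_e=\psi_e(0,0)\psi_e(1,1)-\psi_e(0,1)\psi_e(1,0)\ \ge0 .
$$

Then

$$
\psi_{uv}(y_u,y_v)\,\psi_{uv}(z_u,z_v)=\kappa_e+\Delta_e\,\mathbf 1[e\text{ is aligned}], \tag{5}
$$

where $\kappa_e>0$ depends only on the sums $y_u+z_u$ and $y_v+z_v$.

To check this, first suppose $y_u=z_u$ or $y_v=z_v$. Then $e$ is not aligned, and the two sums determine the left side. Otherwise both sums equal $1$. The left side is then $\psi_e(0,0)\psi_e(1,1)$ if $e$ is aligned and $\psi_e(0,1)\psi_e(1,0)$ if it is not. So we take $\kappa_e=\psi_e(0,1)\psi_e(1,0)$.

Call a triple $(y,z,F)$ *admissible* if $F$ is a set of aligned edges of $H$. Give it the weight

$$
W(y,z,F)=\prod_{v\in D}\lambda_v(y_v)\lambda_v(z_v)\prod_{e\in F}\Delta_e\prod_{e\in E(H)\setminus F}\kappa_e .
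$$

We use three properties.

- By (5), the sum of $W(y,z,F)$ over $F$ is the product of the weights of $y$ and $z$.
- The value $W(y,z,F)$ depends only on $F$ and the vector $y+z$.
- On any component of $(V(H),F)$ that has an edge, the pair $(y_v,z_v)$ is constant, and equals $(1,0)$ or $(0,1)$.

Let $K$ be the union of the components of $(V(H),F)$ that contain a terminal of $J$. Let $\Phi$ exchange $y$ and $z$ on $K$ and leave $F$ unchanged. Every edge of $F$ has both ends in $K$ or neither, so admissibility is preserved. Since $K$ depends only on $F$, the map $\Phi$ is a weight-preserving involution.

*A bijection.* Define two sets of admissible triples.

- $\mathcal T_1$ consists of those with boundary conditions $(\tau^J,\tau^I)$.
- $\mathcal T_2$ consists of those with boundary conditions $(\tau,\tau^{I\cup J})$ in which no path of $F$ joins a terminal of $I$ to a terminal of $J$.

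The pairs $(y_e,z_e)$ at the terminals are as follows.

| | $e\in I$ | $e\in J$ | other $e$ |
|---|---|---|---|
| $\mathcal T_1$ | $(\tau_e,0)$ | $(0,\tau_e)$ | $(\tau_e,\tau_e)$ |
| $\mathcal T_2$ | $(\tau_e,0)$ | $(\tau_e,0)$ | $(\tau_e,\tau_e)$ |

In $\mathcal T_1$, too, no path of $F$ joins $I$ to $J$, since its pair would be $(1,0)$ at one end and $(0,1)$ at the other. In both sets, terminals outside $I\cup J$ are isolated in $F$.

So in both sets, the terminals in $K$ are exactly those of $J$. The table now shows that $\Phi$ maps each set into the other, and hence is a bijection between them. Therefore

$$
Z(\tau^J)Z(\tau^I)=W(\mathcal T_1)=W(\mathcal T_2)\le Z(\tau)Z(\tau^{I\cup J}),
$$

which proves (a).

*The procedure.* Extend $y$ and $z$ to $H$ by $\tau^J$ and $\tau^I$ respectively. Put each aligned edge $e$ into $F$ independently with probability $\Delta_e/(\psi_e(0,0)\psi_e(1,1))$. Apply $\Phi$, and return the first configuration restricted to $D$.

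By (5), the triple $(y,z,F)$ has law proportional to $W$ on $\mathcal T_1$. Its image therefore has law $W/(Z(\tau^I)Z(\tau^J))$ on $\mathcal T_2$.

Now let $x\in A_o$. We claim that *every* admissible triple $(x,z',F)$ with boundary conditions $(\tau,\tau^{I\cup J})$ lies in $\mathcal T_2$. Indeed, a path of $F$ from $I$ to $J$ would carry the pair $(1,0)$ throughout. Its internal vertices lie in $D$ and would show that $x$ links $o$.

Summing over all $z'$ and $F$ gives

$$
\Pr[\mathrm{Merge}_{o,\tau}(y,z)=x]=\frac{w^\tau(x)\,Z(\tau^{I\cup J})}{Z(\tau^I)Z(\tau^J)},
$$

which is (4). ∎

## 4. From simple boundary conditions to all boundary conditions

A *switch* of $\tau$ is a position at which two consecutive entries differ. Let $s(\tau)$ be the number of switches. Call $\tau$ *simple* if $s(\tau)<8t$. There are at most $2m^{8t}$ simple boundary conditions, and they can be listed in polynomial time.

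### 4.1 The recursion tree

Suppose that $s=s(\tau)\ge8t$, and let $\ell=\lfloor s/(2t)\rfloor$. Cut $B$ at the switches numbered $\ell,2\ell,\dots,(2t-1)\ell$. This gives $2t$ intervals, and hence $t$ splits by (3). We call these *the splits of $\tau$*, and fix an order on them.

The *children* of $\tau$ are the $3t$ strings $\tau^I,\tau^J,\tau^{I\cup J}$, as $(I,J,c)$ ranges over its splits.

**Lemma 5.** Every child of $\tau$ has at most $(1-\frac1{4t})s(\tau)$ switches.

*Proof.* Each interval has at least $\ell-1\ge s/(2t)-2\ge s/(4t)$ switches in its interior. Overwriting it with a constant removes them. No new switch is created, because every position between two intervals was already a switch. ∎

Starting from any $\tau$, repeatedly take children, stopping at simple strings. By Lemma 5, the resulting tree has height at most

$$
d=4t\lceil\log_2m\rceil .
$$

It has at most $Q=(4t)^d$ nodes. For every constant $C$, the quantity $C^d$ is polynomial in $m$.

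### 4.2 An ideal trial

Let $\tau$ be non-simple. By Lemma 3, each configuration $x$ has a first split $o(x)$ of $\tau$ such that $x\in A_{o(x)}$. Let $P=\sum_oP_o(\tau)$, summed over the splits of $\tau$.

An *ideal trial* for $\tau$ is the following experiment.

1. Choose a split $o=(I,J,c)$ with probability $P_o(\tau)/P$.
2. Draw independent samples $y\sim\mu^{\tau^J}$ and $z\sim\mu^{\tau^I}$.
3. Compute $x=\mathrm{Merge}_{o,\tau}(y,z)$. If $o(x)=o$, output $x$. Otherwise fail.

Only the split $o(x)$ can lead to the output $x$. By (4), the trial outputs $x$ with probability

$$
\frac{P_{o(x)}(\tau)}{P}\cdot\frac{w^\tau(x)}{P_{o(x)}(\tau)}=\frac{w^\tau(x)}P .
$$

So the output, conditioned on success, has law exactly $\mu^\tau$. By Lemma 4(a), the success probability satisfies

$$
p=\frac{Z(\tau)}P\ \ge\ \frac1t. \tag{6}
$$

Trials therefore give both samples from $\mu^\tau$ and estimates of $Z(\tau)=pP$.

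### 4.3 The extension algorithm

Set

$$
\xi=\frac1{4n},\qquad \alpha=\frac{\xi}{(20t)^d}.
$$

Both are inverse-polynomial, and neither depends on the level.

**Proposition 6.** Suppose that for every simple $\sigma$ we are given

- an $\alpha$-accurate rational estimate $\widetilde Z(\sigma)$ of $Z(\sigma)$, of polynomial bit length, and
- a source of independent exact samples from $\mu^\sigma$.

Then there is a randomised algorithm $\mathrm{Extend}$ with the following property. Given any $\tau\in\{0,1\}^B$ and $\gamma\in(0,1/2)$, it outputs a positive rational that is $\xi$-accurate for $Z(\tau)$ with probability at least $1-\gamma$. Its worst-case running time, including the samples and random bits it reads, is $\mathrm{poly}(N,\log(1/\gamma))$.

*Proof.* Process the recursion tree of $\tau$ from the leaves upwards. At each node $\sigma$ we construct a number $\widetilde Z(\sigma)$ and a sampler $S_\sigma$. At the leaves these are given.

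At an internal node $\sigma$, compute $\widetilde P_o$ and $\widetilde P=\sum_o\widetilde P_o$ from the estimates at its children. A *real trial* is the ideal trial with $\widetilde P_o/\widetilde P$ in step 1 and the children's samplers in step 2. Every call uses fresh samples and fresh random bits.

The sampler $S_\sigma$ repeats real trials until one succeeds.

To define the estimate, run $L=\lceil2Q/\alpha^2\rceil$ real trials. Let $\widetilde p$ be the fraction that succeed, and set $\widetilde Z(\sigma)=\widetilde p\,\widetilde P$.

Let $p'$ be the success probability of a real trial, given the earlier estimates. Call the node *unlucky* if $|\widetilde p-p'|>\alpha$. By Chebyshev's inequality, this has conditional probability at most $1/(4L\alpha^2)\le1/(8Q)$. So the probability of meeting an unlucky node is at most $1/8$.

Bit lengths grow by a factor $O(t)$, plus an additive $O(\log L)$, at each step up the tree. They therefore remain polynomial. Let $T_0$ be a polynomial bound on the expected time needed to read one source sample, or to perform the non-recursive part of a trial.

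**Claim.** Put $\alpha_h=(20t)^h\alpha$. As long as no unlucky node has occurred, each processed node $\sigma$ of height $h$ satisfies:

(i) $\widetilde Z(\sigma)$ is $\alpha_h$-accurate for $Z(\sigma)$;

(ii) the output of $S_\sigma$ is within total variation distance $\alpha_h$ of $\mu^\sigma$;

(iii) $S_\sigma$ has expected running time at most $(6t)^hT_0$.

The claim holds at the leaves. Let $h\ge1$ and write $\beta=\alpha_{h-1}$. Note that $20t\beta\le\alpha_d=\xi\le1/4$.

By induction, each $\widetilde P_o$ is $3\beta$-accurate, and hence so is $\widetilde P$. The probabilities in step 1 are therefore within a factor $e^{\pm6\beta}$ of the ideal ones. This contributes at most $1-e^{-6\beta}\le6\beta$ in total variation. The two samples contribute at most $2\beta$.

So the outcomes of a real and an ideal trial, counting failure as an outcome, are at distance at most $8\beta$. In particular, by (6),

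$$
|p'-p|\le8\beta,\qquad p'\ge\frac1{2t}.
$$

For (i), we have $|\widetilde p-p|\le9\beta$, so $|\widetilde p/p-1|\le9t\beta\le1/2$. Hence $|\ln(\widetilde p/p)|\le18t\beta$. The logarithmic error of $\widetilde p\,\widetilde P$ is at most $18t\beta+3\beta\le20t\beta$, since $t\ge2$.

For (ii), let $\nu$ and $\nu'$ be the sub-probability laws of the successful outputs of the ideal and real trials. They have masses $p$ and $p'$, and

$$
\frac12\Big\|\frac{\nu}{p}-\frac{\nu'}{p'}\Big\|_1\le\frac{\|\nu-\nu'\|_1+|p-p'|}{2p}\le\frac{8\beta}p\le8t\beta\le\alpha_h .
$$

For (iii), the trials are independent and identically distributed, and their expected number is at most $2t$. By Wald's identity, the expected time is at most

$$
2t\big(1+2(6t)^{h-1}\big)T_0\le(6t)^hT_0 .
$$

This proves the claim.

If no node is unlucky, the estimate at the root is $\xi$-accurate. By (iii), the expected time until the construction finishes or completes an unlucky node is at most a polynomial $T_1=O(QL(6t)^dT_0)$.

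Abort and output $1$ if the time exceeds $8T_1$ or if some $\widetilde p$ is zero. The latter cannot happen unless an unlucky node has occurred. By Markov's inequality, the truncated algorithm is $\xi$-accurate with probability at least $1-\frac18-\frac18=\frac34$.

Finally, $\mathrm{Extend}$ returns the median of $O(\log(1/\gamma))$ independent runs. ∎

## 5. From approximate counts to exact samples

Proposition 6 increases the error from $\alpha$ to $\xi$. We now remove this loss by the method of [16].

An *oracle for level $i$* is a deterministic algorithm $\widehat Z_i$ that returns a $\xi$-accurate rational estimate of $Z_i(\tau)$ for **every** $\tau\in\{0,1\}^{B_i}$.

**Proposition 7.** Let $1\le j\le n$, and suppose we have oracles for levels $0,\dots,j-1$. Let $\tau$ be any boundary condition at level $j$. The following can be done in rounds, each using $O(n)$ oracle calls and polynomial additional expected time.

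(a) We can sample exactly from $\mu_j^\tau$. Each round succeeds with probability at least $1/8$.

(b) For any $\varepsilon',\delta'\in(0,1/2)$, we can estimate $Z_j(\tau)$ within a factor $1\pm\varepsilon'$, with probability at least $1-\delta'$, in $O(\varepsilon'^{-2}\log(1/\delta'))$ rounds.

*Proof.* Set $\tau_j=\tau$. For $i=j,j-1,\dots,1$, choose the spin $a$ of $v_i$ with probability proportional to

$$
f_i(\tau_i,a)\,\widehat Z_{i-1}(\tau_i[a]),
$$

and put $\tau_{i-1}=\tau_i[a]$. Let $\pi$ be the law of the resulting configuration. Since the oracles are deterministic, $\pi(x)$ can be computed exactly for any $x$ using $2j$ oracle calls.

By (2), the same procedure with exact partition functions would sample $\mu_j^\tau$. Each of the $j$ conditional probabilities is within a factor $e^{\pm2\xi}$ of its exact value. Since $2j\xi\le1/2$, the ratio $\pi(x)/\mu_j^\tau(x)$ lies in $[1/2,2]$.

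The computable quantity $R(x)=w_j^\tau(x)/\pi(x)$ therefore satisfies

$$
\tfrac12Z_j(\tau)\le R(x)\le2Z_j(\tau),\qquad \mathbb E_{x\sim\pi}R(x)=Z_j(\tau).
$$

Averaging independent copies of $R$ and applying Hoeffding's inequality proves (b).

For (a), put $U=4R(\mathbf 0)$, where $\mathbf 0$ is the all-zero configuration. Then $R(x)\le U\le8Z_j(\tau)$ for all $x$. Draw $x\sim\pi$ and accept it with probability $R(x)/U$.

A round outputs $x$ with probability exactly $w_j^\tau(x)/U$. So it succeeds with probability $Z_j(\tau)/U\ge1/8$, and the accepted configuration has law $\mu_j^\tau$. ∎

## 6. Proof of Theorem 1

We construct oracles $\widehat Z_0,\dots,\widehat Z_{n-1}$ in order, starting with $\widehat Z_0=1$. Put

$$
\gamma=\frac{\delta}{4n\,2^m}.
$$

Suppose that the oracles below level $j$ have been constructed and are correct. We build a *table* for level $j$ in three steps, each using fresh randomness.

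1. **Estimates.** For every simple $\sigma$ at level $j$, use Proposition 7(b) to compute an $(\alpha/2)$-accurate estimate of $Z_j(\sigma)$. Choose the failure probabilities to sum to at most $\delta/(4n)$. Round each estimate to $O(\log(1/\alpha))$ significant binary digits, so that it remains $\alpha$-accurate, and store it.

2. **Samples.** Let $T$ be the worst-case time bound for $\mathrm{Extend}$ with parameter $\gamma$. For every simple $\sigma$, use Proposition 7(a) to generate and store a list of $T$ independent exact samples from $\mu_j^\sigma$.

3. **Random bits.** Store a string of $T$ fair bits.

Since $|\log Z_j(\sigma)|\le\mathrm{poly}(N)$, the rounded estimates have bit length bounded by a polynomial that does not depend on $j$. So one bound $T=\mathrm{poly}(N,\log(1/\delta))$ works at every level.

Define $\widehat Z_j(\tau)$ to be the output of $\mathrm{Extend}$ on $(\tau,\gamma)$ when it uses the stored estimates, and reads the stored lists and the stored bits **from their beginnings**. Once the table is fixed, this is a deterministic algorithm. It runs in polynomial time and makes no call to any other level.

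**Correctness of the oracles.** Condition on the earlier tables, assumed correct, and on the values stored in step 1, assumed accurate. For each fixed $\tau$, the lists and bits have exactly the distribution required by Proposition 6. Hence $\widehat Z_j(\tau)$ fails to be $\xi$-accurate with probability at most $\gamma$.

There are at most $2^m$ boundary conditions. By a union bound, $\widehat Z_j$ is accurate for all of them simultaneously, except with probability $\delta/(4n)$. In particular, it does not matter that later queries depend on the table, or that different queries reuse the same samples.

Thus, given success at earlier levels, level $j$ fails with probability at most $\delta/(2n)$. All the oracles are correct with probability at least $1-\delta/2$.

**The output.** Apply Proposition 7 at level $n$ to the empty boundary condition. If the oracles are correct, part (a) gives an exact sample from $\mu$. Part (b) gives an estimate of $Z$ within a factor $1\pm\varepsilon$, with failure probability at most $\delta/4$.

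**Running time.** There are fewer than $n$ tables, each with at most $2m^{8t}$ simple boundary conditions. Each of these needs polynomially many rounds of Proposition 7. Each round makes $O(n)$ oracle calls, and each call takes polynomial time.

As long as no level has failed, the only steps without a worst-case polynomial bound are the rejection loops in Proposition 7(a) and in simulating rational probabilities. Each iteration ends such a loop with probability at least $1/8$.

These geometric tails give a time bound of the form stated in Theorem 1, within which the algorithm finishes or some level fails, except with probability $\delta/4$. Stop with an arbitrary output if this bound is exceeded. Do the same if an acceptance probability exceeds $1$, which can happen only after a failed level.

The counting algorithm then fails with probability at most $\delta/2+\delta/4+\delta/4=\delta$. The sampler has total variation error at most $\delta/2+\delta/4<\delta$. Together with the reductions of Section 2.1, this proves Theorem 1. ∎

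## 7. Scope

**Nearly planar graphs.** Suppose we are given $k$ vertices whose deletion leaves Euler genus at most $g$. Fixing their spins only changes the other vertex weights and a global factor. Summing over their spins gives an approximation scheme with an extra factor $2^k$ in the running time. This is an FPRAS when $k=O(\log n)$.

**Two layers already contain the general problem.** Consider the grid $[n]^2\times\{0,1\}$ and a ferromagnetic system on an arbitrary graph with vertex set $[n]$. Represent vertex $i$ by row $i$ of the lower layer together with column $i$ of the upper layer. These are joined at $(i,i)$.

Impose equality along the edges of this set, which is consistent with (1), and put $\lambda_i$ on one of its vertices. For each edge $ik$ with $i<k$, put $\psi_{ik}$ on the edge between the layers at $(i,k)$. Set all other weights to $1$. The partition function is unchanged. So extending Theorem 1 from one layer of the grid to two would give an FPRAS for all of #BIS.

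**What is not proved.** The degree of our polynomial is large and grows with $g$; we have not tried to optimise it. The theorem does not cover the Potts model with three or more colours. The merge relies on there being only two spin values, and that model is not known to reduce to #BIS. Whether it has an FPRAS on all planar graphs remains open.
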